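# Solitons, antisolitons and breathers in the quantum relativistic Calogero–Moser system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We diagonalize the hyperbolic relativistic Calogero–Moser (Ruijsenaars) system with arbitrary numbers of particles and antiparticles, for all couplings $0<b<a_-+a_+/2$. We construct the joint eigenfunctions, find all bound states, and prove orthogonality and asymptotic completeness. We also prove that the $S$-matrix factorizes, as conjectured by Ruijsenaars. At $b=a_+/2$ the masses and amplitudes are those of quantum sine-Gordon theory, in both its repulsive and attractive regimes.

## 1. Introduction and results

The relativistic Calogero–Moser system has an interaction length $a_+$, a Compton length $a_-$ and a coupling $b$. Equal charges repel and opposite charges attract. It is a long-standing conjecture that the quantum system with both charges has a factorized $S$-matrix, and that at $b=a_+/2$ it describes sine-Gordon solitons, antisolitons and breathers [R01; HwR, §1]. The best previous results are these.

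- **Classical mechanics.** Ruijsenaars proved the classical counterpart for all particle numbers [R94].
- **Equal charges.** Hallnäs and Ruijsenaars constructed the eigenfunctions and proved factorized asymptotics [HR1, HR3]. Belousov, Derkachov, Kharchev and Khoroshkin proved duality and unitarity [BDKK2, BDKK3]. In this case the $S$-matrix is a scalar and there are no bound states.
- **Opposite charges, two particles.** The Hilbert space theory was developed for $b\in a_-\mathbb N$ in [R00], for $b\in a_+\mathbb N$ by Haworth and Ruijsenaars [HwR], and for a polytope of parameters by Haworth [Hw].

To my knowledge, the mixed-charge problem with three or more particles has remained open. We solve it here.

### The model

Choose units with $a_-=\pi$ and write $a_+=\omega$. We assume
$$0<b<\pi+\omega/2. \tag{1.1}$$
The upper bound is where the two-particle transforms of [HwR, §5] cease to be isometric.

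Put $a_0=(\pi+\omega)/2$, $\hat b=2a_0-b$ and $\Lambda=\pi\mathbb N_0+\omega\mathbb N_0$. The hyperbolic gamma function $G$ satisfies
$$\frac{G(u+i\omega/2)}{G(u-i\omega/2)}=2\cosh u,\qquad \frac{G(u+i\pi/2)}{G(u-i\pi/2)}=2\cosh\frac{\pi u}{\omega},$$
as well as $G(-u)=1/G(u)$ and $\overline{G(u)}=G(-\bar u)$. Its zeros are $ia_0+i\Lambda$, and $G(it)>0$ for $|t|<a_0$. Set
$$c(u)=G(u+ia_0-ib)/G(u+ia_0).$$
A hat on $c$, and on the functions $W,\mathsf K$ below, means $b\to\hat b$. We write $x_{jk}=x_j-x_k$, $\Sigma x=\sum x_j$ and $|x|=\sum|x_j|$. A *tube* is a set $\{|\operatorname{Im}x_j|\le\text{const}\}$.

Let $N=n+m$. The coordinates $x_1,\dots,x_n$ carry charge $+$ and the others carry charge $-$. Put $c_{jk}(u)=c(u)$ for equal charges and $c_{jk}(u)=c(u-i\omega/2)$ for opposite charges. *Bisymmetric* means $S_n\times S_m$-invariant. The Hilbert space $\mathcal H$ consists of bisymmetric functions, with
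$$\langle f,g\rangle=\frac1{n!\,m!}\int_{\mathbb R^N}\bar fg\,\tilde W\,dx,\qquad \tilde W=\prod_{j\ne k}\frac1{c_{jk}(x_{jk})}.$$
The commuting difference operators are
$$H_rf(x)=\sum_{|S|=r}\ \prod_{j\in S,\,k\notin S}\frac{c_{jk}(x_{jk})}{c_{jk}(x_{jk}-i\pi)}\,f(x-i\pi\mathbf 1_S),\qquad 1\le r\le N.$$
Each ratio equals $\sinh\frac\pi\omega(x_{jk}-ib)/\sinh\frac\pi\omega x_{jk}$ for equal charges, and the same with $\cosh$ for opposite charges. The Hamiltonian is $H=\frac12(H_1+H_N^{-1}H_{N-1})$, with $H_0=1$. These operators act on the space $\mathcal D$ of bisymmetric entire functions that decay faster than every exponential on every tube.

### Channels

For integers $1\le\ell<b/\pi$ put $\kappa_\ell=b-\pi\ell$, and let $L$ be the number of such $\ell$. A *letter* is $+$, $-$, or one of the *breathers* $\ell=1,\dots,L$.

A *word* $A=(A_1,\dots,A_{N'})$ gives a sequence of signs $\epsilon(A)$ when each breather is replaced by $+-$. We require $\epsilon(A)$ to have $n$ pluses and $m$ minuses. Let $\operatorname{sgn}A$ be $-1$ raised to the number of pairs in $\epsilon(A)$ with $-$ before $+$.

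For $\theta\in\mathbb R^{N'}$, define $y(\theta)\in\mathbb C^N$ by replacing $\theta_a$ with $(\theta_a-i\kappa_\ell/2,\ \theta_a+i\kappa_\ell/2)$ whenever $A_a=\ell$. Let $E_r$ be the $r$-th elementary symmetric function of the numbers $e^{2\pi y_j(\theta)/\omega}$. It is real.

**Theorem 1 (spectral decomposition).** For each word $A$ and each $\theta$ with distinct entries, formula (3.7) defines a meromorphic function $\psi_A(\cdot,\theta)$, regular on $\mathbb R^N$, with $H_r\psi_A=E_r\psi_A$.

(a) The map $(Uf)_A(\theta)=\langle\psi_A(\cdot,\theta),f\rangle$ extends from $\mathcal D$ to a unitary operator
$$U:\mathcal H\to\bigoplus_A L^2(\theta_1>\dots>\theta_{N'}).$$

(b) $UH_rf=E_r\,Uf$ for $f\in\mathcal D$. Thus $U$ provides commuting self-adjoint extensions of the $H_r$ and of $H$.

(c) If $b<a_0$, and in particular if $b=\omega/2$, this extension of $H$ is the Friedrichs extension of $H|_{\mathcal D}$.

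In particular, the only bound clusters are the breathers. Their masses are $2\cos(\pi\kappa_\ell/\omega)$.

Define the amplitudes
$$\mathsf u(u)=-\frac{c(u)}{c(-u)}=-\frac{\hat c(u)}{\hat c(-u)},\qquad \mathsf t(u)=\frac{\mathsf u(u)\sinh u}{\sinh(ib-u)},\qquad \mathsf r(u)=\frac{\mathsf u(u)\sinh ib}{\sinh(ib-u)},$$
$$S_{\ell\pm}(u)=S_{\pm\ell}(u)=(-1)^{\ell+1}\frac{\sinh(u+i\kappa_\ell/2)}{\sinh(u-i\kappa_\ell/2)}\,\mathsf u(u+i\kappa_\ell/2)\,\mathsf u(u-i\kappa_\ell/2),$$
$$S_{\ell\ell'}(u)=S_{\ell+}(u+i\kappa_{\ell'}/2)\,S_{\ell+}(u-i\kappa_{\ell'}/2).$$

Write $\varphi_{\mathsf a}=\tilde W^{1/2}\psi_{\mathsf a}$ for the eigenfunction of a single letter $\mathsf a$. By Theorem 1 and translation invariance,
$$\varphi_\pm=(\pi\omega)^{-1/2}e^{2ix\theta/\omega},\qquad \varphi_\ell=(2/\pi\omega)^{1/2}e^{2i(x_++x_-)\theta/\omega}\,\Phi_\ell(x_+-x_-),\qquad\|\Phi_\ell\|_{L^2(\mathbb R)}=1.$$
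View $\mathcal H$ as a space of functions on the chamber where the coordinates of each charge decrease. Assign these coordinates, in order, to the letters of $A$, and let $x^{(a)}$ be those of the $a$-th letter.

For each letter choose a smooth real function $h_{\mathsf a}$ with $h_{\mathsf a}''>0$ and $h_+=h_-$. Let $h$ be the operator that $U$ turns into multiplication by $h_A(\theta)=\sum_a h_{A_a}(\theta_a)$. The Hamiltonian $H$ is an example. The velocities are $v_a=\omega h'_{A_a}(\theta_a)/(2|A_a|)$, where $|\pm|=1$ and $|\ell|=2$.

**Theorem 2 (factorized scattering).**

(a) Let $\theta'$ be $\theta$ with $\theta_a,\theta_{a+1}$ interchanged, and let $u=\theta_a-\theta_{a+1}$. Displaying only these two letters,
$$\psi_{\pm\pm}(\theta')=-\mathsf u(u)\psi_{\pm\pm}(\theta),\qquad \psi_{\mp\pm}(\theta')=-\mathsf t(u)\psi_{\pm\mp}(\theta)-\mathsf r(u)\psi_{\mp\pm}(\theta).$$
If $\mathsf a$ or $\mathsf b$ is a breather, then $\psi_{\mathsf{ba}}(\theta')=S_{\mathsf{ab}}(u)\psi_{\mathsf{ab}}(\theta)$.

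(b) Let $\phi\in L^2(\mathbb R^{N'})$ be supported where $\pm(v_a-v_{a+1})>0$ for all $a$. Then, as $t\to\pm\infty$,
$$\Big\|e^{-ith}\!\int\psi_A\,\phi\,d\theta-\frac{\operatorname{sgn}A}{\tilde W^{1/2}}\int e^{-ith_A}\prod_a\varphi_{A_a}(x^{(a)},\theta_a)\,\phi\,d\theta\Big\|\to0 .$$

By (b) and Theorem 1, both multichannel wave operators exist and are unitary. By (a), the scattering operator is the product of the $N'(N'-1)/2$ two-body matrices that reverse the order of the letters.

**The sine-Gordon case.** Let $b=\omega/2$, which satisfies (1.1) for every $\omega$. Put $\xi=2\pi/\omega$ and $\vartheta=\xi u$. The breather masses become $2\sin(\pi\ell\xi/2)$ for $\ell<1/\xi$. The functions $-\mathsf u,-\mathsf t,-\mathsf r$ are the soliton amplitudes of [ZZ] (cf. [HwR]; the common sign is the fermionic exchange sign). The $S_{\mathsf{ab}}$ are their bootstrap fusions. For example,
$$S_{1+}=\frac{\sinh\vartheta+i\cos(\pi\xi/2)}{\sinh\vartheta-i\cos(\pi\xi/2)}.$$
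The dynamics only decides which of two letters overtakes the other. For $H$, the order of the velocities agrees with that of the rapidities among solitons and antisolitons, and for any pair in its centre-of-mass frame. For $h_{\mathsf a}=|\mathsf a|\theta^2$ the orders always agree, so the scattering operator is the sine-Gordon one in every channel. This comparison concerns spectra and $S$-matrices; we do not construct the quantum field.

### Method

We apply the Cherednik operators of the modular dual system to the equal-charge eigenfunction. The six-vertex $R$-matrix then arises as in Jimbo's Schur–Weyl duality [J], in line with the quantum affine symmetry of sine-Gordon theory [BL]. Completeness is proved for small $\omega$ and continued analytically. Breathers appear as residues, in the spirit of [HO], and conditions of wheel type [FO] exclude larger clusters. The asymptotics come from a difference version of Harish-Chandra's constant term.

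## 2. The equal-charge eigenfunction

Put $\mathsf K(u)=G(u-ib/2)/G(u+ib/2)$, $W=\prod_{j\ne k}1/c(z_{jk})$ and $\gamma=G(ib-ia_0)/\sqrt{\pi\omega}$. For a function $f$ of $k$ variables define
$$Q(\lambda)f(z)=\frac{\gamma^k}{k!}\int_{\mathbb R^k}e^{2i\lambda(\Sigma z-\Sigma u)/\omega}\prod_{j,l}\mathsf K(z_j-u_l)\,W(u)f(u)\,du .$$
The Hallnäs–Ruijsenaars function $J=J_N(z,y)$, $z\in\mathbb C^N$, is given by $J_1=e^{2izy/\omega}$ and $J_N=Q(y_N)J_{N-1}(\cdot,y_1,\dots,y_{N-1})$. Set
$$\mathsf v(u)=\frac{c(u)}{c(u-i\omega)}=\frac{\sinh(u-ib)}{\sinh u},\qquad q=e^{-ib}=\mathsf v(+\infty),\qquad \mathsf y_j=e^{2y_j},$$
and let $\tau_j$ be the shift $z_j\mapsto z_j-i\omega$. We use the following results, stated for real $y,\lambda$ and $0<b<2a_0$.

- **(J1)** $J$ is symmetric in $z$ and in $y$, and $J(b;z,y)=J(\hat b;y,z)$ [BDKK2]. For real $x$, $\overline{J(x,y)}=J(-x,y)$.
- **(J2)** For $b<\min(\pi,\omega)$, $J$ is an eigenfunction of $\sum_{|S|=r}\prod_{j\in S,k\notin S}\mathsf v(z_{jk})\prod_{j\in S}\tau_j$ with eigenvalue $e_r(\mathsf y)$. It is also an eigenfunction of the equal-charge $H_r$, with eigenvalue $e_r(e^{2\pi y/\omega})$ [HR1].
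- **(J3)** With $N$ variables on both sides, $Q(\lambda)J=\prod_j\hat{\mathsf K}(y_j-\lambda)J$ [BDKK2].
- **(J4)** Let $\langle f,g\rangle_0=\frac1{N!}\int\bar fg\,W$ for symmetric $f,g$. Then $f\mapsto\hat f(y)=\langle J(\cdot,y),f\rangle_0$ is unitary onto the symmetric $L^2$ space with measure $\hat W\,dy/(N!(\pi\omega)^N)$ [BDKK3]. We call its inverse $\mathcal F$.

Now let $(\omega,b)$ range over a complex neighbourhood of the real parameter region. Put
$$x=\operatorname{Re}z,\quad \beta=\operatorname{Re}\frac b\omega,\quad \eta=-2\operatorname{Im}\frac y\omega,\quad\rho(x)=\beta\sum_{j<k}|x_{jk}|,\quad \eta^*(x)=\max_{w\in S_N}\eta\cdot wx .$$

**Lemma 1.** For $\max|\eta_{jk}|<2\beta$ and $z\in\mathbb C^N$, the function $J$ is jointly meromorphic in $(z,y,\omega,b)$. Its poles lie on hyperplanes $z_{jk}\in i(\mathbb Q\pi+\mathbb Q\omega+\mathbb Qb)$. On each tube, once its finitely many poles are cleared by linear factors, it is
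$$O\big((1+|x|)^Ce^{-\rho(x)+\eta^*(x)}\big), \tag{2.1}$$
locally uniformly in $(y,\omega,b)$. For $|\operatorname{Im}z_j|<\operatorname{Re}\hat b/2$ there are no poles and the constant is $O(e^{C|y|})$. For real $z$ the constant is independent of $\operatorname{Re}(y/\omega)$.

*Proof.* The asymptotics of $G$ are locally uniform in complex periods [R99, Appendix A]. They give $\mathsf K(u)\sim e^{-b|u|/\omega}$ and $1/(c(u)c(-u))\sim e^{2b|u|/\omega}$ on $\mathbb R$, with corresponding bounds on horizontal strips.

Let $x\in\mathbb R^N$ and $u\in\mathbb R^{N-1}$ be decreasing. Put
$$\delta=\sum_j\big((u_j-x_j)_++(x_{j+1}-u_j)_+\big),\qquad \mathsf n(s)=\#\{x_j>s\}-\#\{u_j>s\}.$$
Then
$$\sum_{j<k}|x_{jk}|+\sum_{j<k}|u_{jk}|-\sum_{j,k}|x_j-u_k|=-\int \mathsf n(\mathsf n-1)\,ds\le-2\delta. \tag{2.2}$$
With $\eta'=(\eta_1,\dots,\eta_{N-1})$ we also have
$$\eta_N(\Sigma x-\Sigma u)+\eta'^*(u)\le\eta^*(x)+\delta\max|\eta_{jk}|.$$
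To see this, subtract $\eta_N$ from every $\eta_j$, and compare $u_j$ with $x_j$ or $x_{j+1}$ according to the sign of its coefficient.

Write $J$ as a single $N(N-1)/2$-fold integral. Its integrand is $O(\exp(-\rho(x)+\eta^*(x)-\varepsilon\sum\delta))$, the sum running over all levels. Every integration variable is bounded by $|x|+\sum\delta$. This proves the claims for $|\operatorname{Im}z_j|<\operatorname{Re}\hat b/2$.

Given a larger tube, write the integrand as $F/\prod l_j$, with $F$ holomorphic on a tube of twice the width. Each $l_j$ is a difference of two variables plus a constant, and is nonzero at real points.

Suppose the $l_j$ are dependent as forms in the integration variables. Then a signed sum of some of them equals an affine form $\lambda(z,\omega,b)$. If $\lambda\not\equiv0$, insert $1=\sum\pm l_j/\lambda$. If $\lambda\equiv0$, insert the relation divided by its $l_j$ of largest index. After finitely many steps, the denominator of each term involves only independent forms, apart from factors $\lambda$.

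In such a term, translate each integration variable by a suitable $z_j$, or by zero, so that these forms no longer contain $z$. The integral is then holomorphic on the tube and obeys (2.1). Poles depending only on $(\omega,b)$ are absent, since $J$ is regular for real $z$. Superfluous linear factors can be divided out by the maximum principle. ∎

By analytic continuation, (J2) now holds for all $b$, and (J3) holds for $|\operatorname{Im}(y_j-\lambda)|<b/2$.

Split $\{1,\dots,N\}$ into consecutive blocks $B_1,\dots,B_{N'}$. Write $j\prec k$ if $j$ lies in an earlier block than $k$. Put
$$\rho_{\rm out}(z)=\frac b\omega\sum_{j\prec k}z_{jk},\qquad\hat C(y)=\prod_{j\prec k}\hat c(y_{jk}).$$
Let $\mathbf r=\mathbf r(g)$ be the vector that is constant on blocks, vanishes on the last block, and drops by $g_a$ from $B_a$ to $B_{a+1}$.

**Lemma 2.** Let $x,\omega,b$ be real and $\operatorname{Im}y_1<\dots<\operatorname{Im}y_N<\operatorname{Im}y_1+b$. As all $g_a\to\infty$,
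$$e^{\rho_{\rm out}(x+\mathbf r)-2i\mathbf r\cdot y/\omega}J(x+\mathbf r,y)\to\hat C(y)\prod_aJ(x_{B_a},y_{B_a}).$$

*Proof.* We use induction on $N$, proving also that $|J(x,y)|\le Ce^{-\rho(x)+\eta\cdot x}$ for decreasing $x$. Integrate over decreasing $u$ in the recursion. By (2.2), the integrand divided by $e^{-\rho(x)+\eta\cdot x}$ is at most
$$C\exp\Big(-2\beta\delta+\sum_j(\eta_j-\eta_N)(u_j-x_j)\Big)\le Ce^{-\varepsilon\sum|u_j-x_j|}.$$
This gives the bound, and it permits dominated convergence after the shifts $u_j\mapsto u_j+\mathbf r_j$.

In the limit the integral factorizes over the blocks. The last block gives the recursion for its own $J$. Every other block $B$ acquires a factor $e^{b(\Sigma x_B-\Sigma u_B)/\omega}$ and so gives $Q(y_N-ib/2)J(\cdot,y_B)$. Now use (J3) and $\hat{\mathsf K}(u+ib/2)=\hat c(u)$. ∎

## 3. The mixed-charge eigenfunctions

We identify functions of $x$ with functions of $z$ by
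$$z_j=x_j-i\omega/4\quad(j\le n),\qquad z_j=x_j+i\omega/4\quad(j>n).$$
In the variables $z$, the $H_r$ are the equal-charge operators. Let $s_j$ be the simple transpositions, and define
$$T_j=q+\mathsf v(z_{j,j+1})(s_j-1),\qquad \sigma F(z)=F(z_N-i\omega,z_1,\dots,z_{N-1}),$$
$$Y_j=T_j\cdots T_{N-1}\,\sigma\,T_1^{-1}\cdots T_{j-1}^{-1}.$$
These operators commute with the $H_r$, because $\mathsf v$ is $i\pi$-periodic and the $H_r$ are symmetric with $i\omega$-periodic coefficients. We recall some standard facts [C; M, Chapters 4–5].

- The $T_j$ and $\sigma^{\pm1}$ represent the affine Hecke algebra $\mathbb H$, with $T_j-T_j^{-1}=q-q^{-1}$. We have $T_jF=qF$ if and only if $s_jF=F$.
- The $Y_j$ commute, and symmetric polynomials in them are central. On symmetric functions, $e_r(Y)$ is the first operator in (J2).
- For symmetric $f_0$ and a Laurent polynomial $p(\mathsf y)$, we have $T_jp(Y)f_0=(\mathsf T_jp)(Y)f_0$, where $\mathsf T_j=q+\mathsf v(y_{j+1,j})(s_j-1)$. The operators $\mathsf T_j$ and $\mathsf y_j$ form a faithful representation of $\mathbb H$.

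We adjoin to $\mathbb H$ the square root of the total shift $\Theta=\sigma^N=\prod Y_j$. The module $\mathcal M=\mathbb HJ(\cdot,y)=\mathbb C[Y]J$ is spanned by $N!$ fixed monomials in $Y$ applied to $J$. Its elements obey (2.1). We will often use
$$F(s_jz)=F(z)+\frac{((T_j-q)F)(z)}{\mathsf v(z_{j,j+1})}. \tag{3.1}$$

**Lemma 3.** For bisymmetric $p$, the function $p(Y)J$ has at most simple poles. They lie on $x_{jk}\in-i(\hat b+\Lambda)$ for equal charges and on $x_{jk}\in-i(\hat b-\omega/2+\Lambda)$ for opposite charges. Orders add when these hyperplanes coincide. In particular, under (1.1) the function is regular for real $x$.

*Proof.* By joint meromorphy, we may assume that $\pi,\omega,b$ are real and rationally independent, with $b<\pi$.

Let $o(t)=o(-t)\ge0$ be the pole order of $J$ along $z_{12}=it$. It vanishes for $|t|<\hat b$. Solving the equation $e_1(Y)J=e_1(\mathsf y)J$ for the term $\tau_2J$ gives
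$$o(t)\le\max\big(o(t-\omega),o(t-2\omega)\big)+\mathbf 1_{\{t-\omega+b\in\pi\mathbb Z\}}.$$
Since $\hat b>\omega$, induction shows that $J$ has at most simple poles, on $z_{jk}\in-i(\hat b+\Lambda)$.

Consider the affine roots $\alpha=z_{kj}+i\omega l$. Such a root is positive if $l>0$, or if $l=0$ and $j<k$. All poles of elements of $\mathcal M$ lie on hyperplanes $\alpha=it$ with $t\in\pi\mathbb Z\cup(b+\pi\mathbb Z)$. Let $o(\alpha,t)$ be the largest order that occurs in $\mathcal M$.

This number is unchanged when $\sigma$ acts on $\alpha$. By (3.1), it is also unchanged under $s_j$ unless $\alpha=\pm z_{j,j+1}$. These moves connect all roots of a given sign, so we may compute $o(\alpha,t)$ with $|l|$ large. There the finitely many spanning functions have only the poles inherited from shifts of $J$. Hence $o(\alpha,t)\le1$, and it vanishes unless $\alpha$ is positive and $t\in b-\pi-\pi\mathbb N_0$.

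In the variables $x$ these are the stated hyperplanes, together with the case $l=0$ for equal charges. That case occurs for only one order of the pair, so bisymmetry excludes it. ∎

Let $\epsilon$ range over sign sequences with $n$ pluses and $m$ minuses. They label basis vectors $\mathbf e_\epsilon$ of $(\mathbb C^2)^{\otimes N}$. Put $\epsilon^0=(+^n-^m)$ and $\epsilon^1=(-^m+^n)$, and let $w_\epsilon$ be the shortest permutation taking $\epsilon^0$ to $\epsilon$. For bisymmetric $p$ define
$$p_\epsilon=\mathsf T_{w_\epsilon}p,\qquad V_p(y)=\sum_\epsilon e^{\epsilon\cdot y/2}p_\epsilon(\mathsf y)\,\mathbf e_\epsilon .$$
Let $R_j(u)$ act on the factors $j,j+1$. It is the identity on equal signs, and on opposite signs it is
$$\frac{\sinh ib+\mathsf P\sinh u}{\sinh(u+ib)},\qquad \mathsf P=\text{the flip}.$$
It is unitary for real $u$.

If $\epsilon_j=\epsilon_{j+1}$, then $p_\epsilon$ is $s_j$-invariant. Otherwise $p_{\cdots-+\cdots}=\mathsf T_jp_{\cdots+-\cdots}$. Solving these relations for $s_jp_\epsilon$ gives
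$$V_p(s_jy)=R_j(y_{j,j+1})V_p(y). \tag{3.2}$$
Put $d(y)=\prod_{j<k}\sinh(y_{jk}+ib)$.

**Lemma 4.** There is a unique meromorphic row vector $\Psi=(\Psi_\epsilon)$ with
$$p(Y)J(\cdot,y)=\Psi(\cdot,y)V_p(y)\quad\text{for all bisymmetric }p. \tag{3.3}$$
It satisfies
$$\Psi(x,y)=\Psi(x,s_jy)R_j(y_{j,j+1}). \tag{3.4}$$
Moreover, $d\,\Psi_\epsilon=P_\epsilon(Y;y)J$ and $V_{P_\epsilon}(y)=d(y)\mathbf e_\epsilon$. Here $P_\epsilon$ is a bisymmetric polynomial in $Y$ whose coefficients are Laurent polynomials in $q$ and the $e^{y_j/2}$.

*Proof.* For generic $y$, both $p(Y)J$ and $V_p(y)$ depend only on the $\binom Nn$ values of $p$ on the orbit of $\mathsf y$.

Let $\mathsf y^\circ=(\mathsf y_{m+1},\dots,\mathsf y_N,\mathsf y_1,\dots,\mathsf y_m)$. Suppose that, of these values, only $p(\mathsf y^\circ)$ is nonzero. Then only the longest term of $\mathsf T_{w_{\epsilon^1}}$ contributes, so
$$V_p(y)=e^{\epsilon^1\cdot y/2}\,p(\mathsf y^\circ)\prod_{j\le m<k}\mathsf v(y_{kj})\ \mathbf e_{\epsilon^1}. \tag{3.5}$$
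Define $P_\epsilon=e^{-\epsilon\cdot y/2}P^0_\epsilon$ by
$$P^0_{\epsilon^1}=d(y)\prod_{j\le m,\ k\le n}\frac{Y_k-\mathsf y_j}{q\mathsf y_{m+k}-q^{-1}\mathsf y_j},\qquad P^0_{\cdots+-\cdots}=-\mathsf T_jP^0_{\cdots-+\cdots},\tag{3.6}$$
where $\mathsf T_j$ acts on the parameter $y$. The denominators divide $d$, so the coefficients are Laurent polynomials.

For $\epsilon=\epsilon^1$, (3.5) gives $V_{P_\epsilon}=d\,\mathbf e_\epsilon$. With $u=y_{j,j+1}$, the recursion reads
$$\sinh(u)\,P_{+-}(y)=\sinh(ib)\,P_{-+}(y)-\sinh(u+ib)\,P_{-+}(s_jy).$$
So (3.2) gives $V_{P_\epsilon}=d\,\mathbf e_\epsilon$ for every $\epsilon$. The map from values on the orbit to $V_p(y)$ is therefore bijective. This proves (3.3), and (3.4) follows from uniqueness. ∎

For $n=m=1$, (3.6) reproduces the function of [HwR, §2], up to normalization and a reflection of $y$.

Put $\mathbf s_\pm=\mathbf e_\pm$, $\mathbf s_\ell=(\mathbf e_{+-}-(-1)^\ell\mathbf e_{-+})/\sqrt2$ and $\mathbf s_A=\bigotimes_a\mathbf s_{A_a}$. Let the blocks be the letters of $A$, and let $\operatorname{Res}$ denote the residue in $y_{j,j+1}$ at $-i\kappa_\ell$ for each breather. Define
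$$\psi_A(x,\theta)=\operatorname{sgn}A\ \frac{q^{(nm-N+N')/2}}{(\pi\omega)^{N/2}}\ \prod_{\text{breathers}}\nu_\ell^{1/2}\ \frac{\operatorname{Res}\Psi(x,y)\,\mathbf s_A}{\hat C(y)}\bigg|_{y=y(\theta)}, \tag{3.7}$$
$$\nu_\ell=\frac{4\pi\sin(\pi\kappa_\ell/\omega)}{G(i(b-a_0+\kappa_\ell))\,G(i(b-a_0-\kappa_\ell))}.$$
By (1.1), $0<\kappa_\ell<\omega/2$ and $0<b\pm\kappa_\ell<2a_0$, so $\nu_\ell>0$. Lemmas 3 and 4 give the regularity and the eigenvalue equations in Theorem 1.

*Proof of Theorem 2(a).* For the letters $\pm$, the claim is (3.4). For breathers, note that
$$\operatorname{Res}_{u=-i\kappa_\ell}R(u)=2i\sin\kappa_\ell\ \mathbf s_\ell\mathbf s_\ell^{T}. \tag{3.8}$$
By (3.4), the residue of $\Psi$ therefore contains the tensor factor $\mathbf s_\ell^T$. This holds first for generic $b$, and then for all $b$ by continuity.

Take the residue in $y_{12}$ of
$$\Psi(y_1,y_2,y_3)=\Psi(y_3,y_1,y_2)R_1(y_{13})R_2(y_{23})$$
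and apply it to $\mathbf e_{-++}$ or $\mathbf e_{+--}$. This shows that the unnormalized function for $(\ell,\pm)$ is $\sinh y_{13}/\sinh(y_{13}+ib)$ times the one for $(\pm,\ell)$. Including the factors $\hat C$ and $\operatorname{sgn}A$ gives $S_{\ell\pm}$. Applying this scalar identity to both constituents of a second breather gives $S_{\ell\ell'}$. ∎

All these exchange matrices are unitary.

## 4. Completeness

In this section we prove that $U$ is an isometry. Write $F^*(y)=\overline{F(\bar y)}$, conjugating the parameters too if they are complex. Put
$$D=dd^*,\qquad \tilde f_\epsilon(y)=\langle\Psi_\epsilon(\cdot,\bar y),f\rangle .$$
The function $D$ is a symmetric Laurent polynomial in $\mathsf y$.

### 4.1 Reduction to equal charges

For bisymmetric $p$ and $f$, define the symmetric function
$$\mathcal A_pf=\sum_{w\in S_N/(S_m\times S_n)}w\Big(\prod_{j\le m<k}\mathsf v(z_{kj})\cdot\bar p(Y_N,\dots,Y_1)\,\Theta^{-1/2}\sigma^nf\Big).$$
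Until Lemma 5, take $1.4<b<1.6$ with $b/\pi$ irrational.

The Hecke symmetrizer $\mathsf S=q^{-N(N-1)/2}\sum_wq^{\operatorname{length}(w)}T_w$ equals $\sum_ww\circ\prod_{j<k}\mathsf v(z_{kj})$ [M, §5.5]. On polynomials in $\mathsf y$ it acts as $\sum_ww\circ\prod_{j<k}\mathsf v(y_{jk})$. So the weighted coset sum in $\mathcal A_p$ is $\mathsf S/([n]![m]!)$, where $[k]=\sin kb/\sin b$.

For symmetric $f_0$ we claim that
$$\mathcal A_p\,p'(Y)f_0=\Gamma_{pp'}(Y)f_0,\qquad \Gamma_{pp'}=V_p^*\cdot V_{p'}. \tag{4.1}$$
Indeed, $\sigma^n=Y_{m+1}\cdots Y_NT_{w_{\epsilon^1}}$. So the first identity holds with
$$\Gamma_{pp'}=\sum_{w\in S_N/(S_m\times S_n)}w\Big(\prod_{j\le m<k}\mathsf v(y_{jk})\ \bar p(\mathsf y^\circ)\,e^{\epsilon^1\cdot y}\,p'_{\epsilon^1}(\mathsf y)\Big).$$
This expression is symmetric in $y$, and so is $V_p^*\cdot V_{p'}$, by (3.2) and unitarity. By linearity it suffices to compare them for $p$ as in (3.5). Both then reduce to the same single term.

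Now let $\omega$ be small. Call a function *tame* if it is holomorphic and $O(e^{-\rho(x)-\varepsilon|x|})$ on a tube of fixed width at most $\pi/8$. The $T_j$ preserve tameness, and $\sigma$ reduces the width by $\omega$. We will apply to tame functions only products of generators whose lengths are bounded in terms of $N$. This is legitimate once $\omega$ is below a threshold depending on $N$.

Cherednik's weight
$$\Delta=W\prod_{j<k}\mathsf v(z_{kj})=\prod_{j<k}\frac1{c(z_{jk})c(z_{kj}-i\omega)}$$
is holomorphic on these tubes. It is $\sigma$-invariant, and $\Delta\,\mathsf v(z_{j,j+1})$ is $s_j$-invariant. So for the form $\mathsf B(f,g)=\int_{\mathbb R^N}fg\Delta\,dz$, the transposes of $T_j$ and $\sigma$ are $T_j$ and $\sigma^{-1}$.

The map $f^\star(z)=\overline{f(\bar z_N,\dots,\bar z_1)}$ turns $T_j$ into $T_{N-j}^{-1}$ and $\sigma$ into $\sigma^{-1}$. Hence
$$\mathsf B((Y_jf)^\star,g)=\mathsf B(f^\star,Y_{N+1-j}g).$$

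On the contour where the mixed coordinates $x$ are real, $\Delta$ equals $\tilde W$ times the factors $\mathsf v(x_{kj})$ for equal charges. There we also have $\bar f=\Theta^{-1/2}\sigma^mf^\star$ for bisymmetric $f$. Averaging over $S_n\times S_m$ and moving the contour gives
$$[n]![m]!\,\langle f,g\rangle=\mathsf B(f^\star,\Theta^{-1/2}\sigma^ng).$$
Therefore
$$\langle p(Y)f_0,f\rangle=\langle f_0,\mathcal A_pf\rangle_0 . \tag{4.2}$$
These contour shifts remain valid when one of the two functions is $J(\cdot,y)$ with $y$ real. So for tame $f_0$ and $f$,
$$\widehat{e_r(Y)f_0}=e_r(\mathsf y)\hat f_0,\qquad \widehat{\mathcal A_pf}=V_p^*\cdot\tilde f. \tag{4.3}$$

Let $\mathcal D_M\subset\mathcal D$ consist of the bisymmetric polynomials in $x$ multiplied by
$$e^{-x\cdot x}\prod_{j\ne k}\prod_{|l|\le M}\sinh^M(z_{jk}+i\omega l).$$
For every $K$, this space is dense in the bisymmetric part of $L^2(e^{K|x|}\tilde W\,dx)$.

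**Lemma 5.** Let $(\omega,b)$ be near the region (1.1), and let $C>0$. If $M$ is large and $f\in\mathcal D_M$, then $d^*\tilde f$ is holomorphic in $(y,\omega,b)$ and is $O(e^{-C|y|})$. The bound is locally uniform in $(\eta,\omega,b)$ for $\max|\eta_{jk}|<2\beta$.

*Proof.* Holomorphy follows from Lemmas 1, 3 and 4. Any product of at most $M$ generators maps $f$ to an entire function with Gaussian decay, because the sinh factors absorb all denominators. For such functions (4.3) continues analytically to all parameters.

By Lemma 1, their equal-charge transforms are bounded uniformly in $\operatorname{Re}(y/\omega)$. So $\widehat{\mathcal A_pf}$ remains bounded after multiplication by high powers of the $e_r(\mathsf y^{\pm1})$, and hence decays at any prescribed exponential rate (compare [BK]). Take $p=P_\epsilon$ in (4.3). ∎

### 4.2 Couplings without bound states

**Proposition 6.** For $0<b<\pi$, large $M$ and $f\in\mathcal D_M$,
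$$(\pi\omega)^N\|f\|^2=\frac1{N!}\int_{\mathbb R^N}I(y)\,dy,\qquad I=\hat W\,\tilde f^*\cdot\tilde f. \tag{4.4}$$

*Proof.* First take $b$ and $\omega$ as in §4.1. Let $(p_\mu)$ be a basis of the bisymmetric Laurent polynomials over the symmetric ones, and let $\Gamma=(\Gamma_{p_\mu p_\nu})$.

By Lemma 4, $\Gamma'=D\Gamma^{-1}$ has entries that are symmetric Laurent polynomials, up to a factor $e^{\Sigma y}$. By (4.1), the identity
$$D(Y)f=\sum_{\mu,\nu}p_\mu(Y)\Gamma'_{\mu\nu}(Y)\mathcal A_{p_\nu}f \tag{4.5}$$
holds on bisymmetric vectors of the faithful polynomial representation. It therefore holds in $\mathbb H$ after right multiplication by the Hecke idempotent of $S_n\times S_m$. Hence it holds for all bisymmetric functions.

Define
$$\phi_\mu=\sum_\nu(\Gamma^{-1})_{\mu\nu}\widehat{\mathcal A_{p_\nu}f},\qquad f_\mu=\mathcal F\phi_\mu,\qquad g=f-\sum_\mu p_\mu(Y)f_\mu .$$
Since $D$ has no zeros for $|\operatorname{Im}y_j|\le\pi/8$, the $\phi_\mu$ are holomorphic there and decay as fast as we wish.

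Put $Z_j=e^{2z_j}$. By (J1), the first identity in (4.3) also holds for the dual system. So $(\sum_j(Z_j+Z_j^{-1}))^Kf_\mu$ is again the image under $\mathcal F$ of a rapidly decaying function. By Lemma 1, $f_\mu$ and $g$ are $O(e^{-\rho(x)-K|x|})$ on a fixed tube. Here $K$ may be any number fixed in advance, provided $\omega$ is small enough.

We show that $g=0$. Call a function *torsion* if a nonzero Laurent polynomial in $Y$ annihilates it. Multiplying that polynomial by its permutations, we may take it to be symmetric. By (4.3) and (4.5), $D(Y)g=0$, so $g$ is torsion.

By centrality, $\mathbb H$ preserves torsion. So does the Knop–Sahi operator $Z_N\sigma$ [K], because
$$Z_N\sigma\,Y_{j+1}=Y_j\,Z_N\sigma,\qquad Z_N\sigma\,Y_1=e^{2i\omega}Y_N\,Z_N\sigma.$$
Since $T_jZ_jT_j=Z_{j+1}$, multiplication by every $Z_j$ preserves torsion.

For $0\le\lambda_j\le N-j$, the function $\mathsf S(Z^\lambda g)$ is thus symmetric, tame and torsion. It vanishes by (4.3) and (J4). The matrix $(wZ^\lambda)_{w,\lambda}$ is generically invertible, so $g=0$.

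Now (4.2) gives $\|f\|^2=\sum_\mu\langle f_\mu,\mathcal A_{p_\mu}f\rangle_0$. By (J4) and (4.3), this is (4.4).

Finally, both sides of (4.4) are real-analytic in $\omega>0$ and $0<b<\pi$. On the right, integrate over $\omega\mathbb R^N$ for slightly complex $\omega$. There $D$ is bounded away from zero, $\hat W$ grows at most exponentially, and Lemma 5 applies. One value of $M$ serves for any compact set of parameters. ∎

### 4.3 Continuation in the coupling

Fix $\omega>0$, and assume for now that $2b,3b\notin\pi\mathbb Z$. We allow $b$ to be slightly complex, and write $\equiv$ for congruence modulo $i\pi$. We work in the tube
$$|\operatorname{Im}y_j|<\tfrac12\min(\operatorname{Re}b,\operatorname{Re}\hat b).$$
By (1.1), it contains all the points $y(\theta)$.

Call a symmetric function $I$ of any number of variables *admissible* if $DI$ is holomorphic and exponentially decaying in this tube, and vanishes on both of the sets
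$$y_{12}\equiv0\qquad\text{and}\qquad y_{12}\equiv y_{23}\equiv ib .$$

**The integrand of (4.4) is admissible.** The weight $\hat W$ is holomorphic in the tube and divisible by $\sinh y_{12}$. By (3.4), the holomorphic vector $F=d^*\tilde f$ satisfies
$$\sinh(u-ib)F(s_jy)=-\sinh(u+ib)R_j(u)F(y),\qquad u=y_{j,j+1}.$$
At $u\equiv ib$ this forces $F_{++}=F_{--}=0$ and $F_{+-}=\pm F_{-+}$ in the positions $j,j+1$. If this holds for both $j=1$ and $j=2$, then $F=0$.

**Residues preserve admissibility.** Take the residue of an admissible $I$ at $y_{12}=-i\kappa_\ell$. Its possible poles linking this pair to a third variable are
$$y_3\equiv y_1-ib,\quad y_1,\quad y_2,\quad y_2+ib .$$
They are distinct and simple, and $DI$ vanishes on each of them. So the residue is holomorphic in $\theta=(y_1+y_2)/2$ and admissible in the remaining variables. We obtain commuting operations
$$\mathcal R_\ell I=2\pi i\int_{\mathbb R}\operatorname{Res}_{y_{12}=-i\kappa_\ell}I\ d\theta ,$$
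each of which removes two variables. On a function of $k$ variables, put $\mathcal I=\frac1{k!}\int_{\mathbb R^k}$.

**Crossing a threshold.** Let $\operatorname{Re}b$ cross $\pi\ell$, with $\operatorname{Im}b>0$ small. Define $\mathcal I'$ like $\mathcal I$, but with contours at small positive heights that decrease with the index. Choose the heights and their gaps larger than $|\operatorname{Re}\kappa_\ell|$. Then $\mathcal I'I$ is analytic across the threshold.

Raise the real contours to these heights one at a time. Each residue pairs two variables, which then have no poles with any other variable. There are $N!/(2^kk!(N-2k)!)$ ways to form $k$ pairs. Before the threshold the poles crossed are $y_{jk}=-i\kappa_\ell$. After it they are $y_{jk}=i\kappa_\ell$, whose residues have the opposite sign by symmetry. Hence
$$\mathcal I=\mathcal I'e^{\mathcal R_\ell/2}\quad\text{before the threshold},\qquad \mathcal I=\mathcal I'e^{-\mathcal R_\ell/2}\quad\text{after it}.$$
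So $\mathcal I$ continues to $\mathcal Ie^{\mathcal R_\ell}$, and (4.4) continues to
$$(\pi\omega)^N\|f\|^2=\mathcal I\,e^{\mathcal R_1+\dots+\mathcal R_L}I. \tag{4.6}$$

**Evaluating the residues.** Let $b$ be real and $y_{12}=-i\kappa_\ell$, so that $\bar y=s_1y$. Put $F=(\operatorname{Res}\tilde f^*)\,\mathbf s_\ell$. By (3.4) and (3.8),
$$\operatorname{Res}\tilde f^*=\mathbf s_\ell^T\otimes F,\qquad F=2i\sin\kappa_\ell\ \tilde f^*(\bar y)\,\mathbf s_\ell.$$
It follows that
$$2\pi i\operatorname{Res}I=-\frac{\pi\hat W(y)}{\sin\kappa_\ell}|F|^2 .$$
Since $G(u+ia_0)G(-u+ia_0)=4\sinh u\,\sinh(\pi u/\omega)$, we have
$$-\frac{\pi}{\sin\kappa_\ell\ \hat c(i\kappa_\ell)\hat c(-i\kappa_\ell)}=\nu_\ell .$$
The remaining factors of $\hat W$ equal $|\hat C(y)|^{-2}$. The same computation applies to several pairs at once.

Comparing with (3.7), and using Theorem 2(a) to order the rapidities, we see that (4.6) says
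$$\|f\|^2=\sum_A\int_{\theta_1>\dots>\theta_{N'}}|\langle\psi_A(\cdot,\theta),f\rangle|^2\,d\theta. \tag{4.7}$$

**The excluded couplings.** Multiply an integrand in (4.6) by the function $D$ of its unpaired variables. The product is an exponentially decaying holomorphic function divided by sinh factors, and it is holomorphic for generic $b$. So its only possible polar divisors are of the form $b=\text{const}$. These do not occur, because (3.7) is regular in $b$ at distinct $\theta_a$.

The product is also symmetric in the unpaired variables and vanishes on their diagonals. It is therefore divisible by $\prod\tanh^2y_{jk}$ near the real locus. Since $\tanh^2u\le|\sinh(u+ib)|^2$, the maximum principle gives an integrable majorant for the integrand, locally uniformly in real $b$. Letting $b$ increase to an excluded value proves (4.7) there too.

Thus $U$ extends from $\mathcal D_M$ to an isometry. By density in the weighted spaces, it is given by its integral formula on every function that decays faster than all exponentials.

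## 5. The Hamiltonians

For $S\subset\{1,\dots,N\}$, let $\tilde W_S$ consist of the factors of $\tilde W$ for pairs not separated by $S$. Put
$$\mathcal B_Sf(x)=\Big(f\Big/\prod_{j\in S,\,k\notin S}c_{jk}(x_{jk})\Big)\Big(x-\frac{i\pi}2\mathbf 1_S\Big).$$
The quotient is holomorphic near $\mathbb R^N-is\mathbf 1_S$ for $0\le s\le\pi$. This holds for $f\in\mathcal D$, and also for the eigenfunctions, since the zeros of $1/c_{jk}$ cancel the poles in Lemma 3. A contour shift therefore gives
$$\langle g,\chi H_rf\rangle=\frac1{n!m!}\sum_{|S|=r}\int\chi\Big(x+\frac{i\pi}2\mathbf 1_S\Big)\,\overline{\mathcal B_Sg}\ \mathcal B_Sf\ \tilde W_S\,dx, \tag{5.1}$$
whenever $\chi$ is holomorphic along the shift and the integrands decay exponentially. Taking $\chi=1$, with one function in $\mathcal D$ and the other an eigenfunction, proves Theorem 1(b).

**Lemma 7.** The projection $UU^*$ commutes with multiplication by bounded functions of $E=\sum_j\cosh(2\pi y_j/\omega)$.

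*Proof.* Let $\psi=U^*\phi$, with $\phi$ smooth and compactly supported in the open chambers. By (2.1), the integrands in (5.1) for $f=g=\psi$ grow at most like a polynomial times $e^{2\kappa|x|/\omega}$. Here $\kappa=\max(b-\pi,0)$.

Condition (1.1) says that $2\kappa/\omega<1$. Choose $\lambda$ with $2\kappa/\omega<\lambda<1$, and put
$$\chi=\prod_j(1+\varepsilon\cosh\lambda x_j)^{-1}.$$
Then (5.1) applies with $r=1$. After one coordinate is shifted by $i\pi/2$, we have $|\chi|\le1$ and $\operatorname{Re}\chi\ge\cos(\lambda\pi/2)|\chi|$.

The left side of (5.1) is bounded as $\varepsilon\to0$, because $H_1\psi=U^*E_1\phi\in\mathcal H$. By Fatou's lemma, each $\mathcal B_{\{j\}}\psi$ is square integrable. Dominated convergence then gives (5.1) with $\chi=1$, so $\langle\psi,H_1\psi\rangle\ge0$. The mirror argument treats $H_N^{-1}H_{N-1}$.

Hence $\langle\psi,H\psi\rangle$ is real, and $\|U^*e^{-itE}\phi\|^2$ has zero derivative in $t$. This proves the lemma. ∎

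## 6. Asymptotics, surjectivity and scattering

Use the blocks of a word $A$. Let $z$ range over a compact set on which $\operatorname{Re}z_{jk}\ne0$ within each block. For $F\in\mathcal M$ put
$$[F](g)=e^{\rho_{\rm out}(z+\mathbf r)}F(z+\mathbf r),\qquad \mathbf r=\mathbf r(g).$$
Let $k_a$ be the last index of $B_a$.

**Lemma 8.** For every $K$, on each closed subcone of $(0,\infty)^{N'-1}$,
$$[F](g)=\sum_sQ_s(g)e^{s\cdot g}+O(e^{-K|g|})$$
as $|g|\to\infty$, locally uniformly in $z$ and $y$. The sum is finite, the $Q_s$ are polynomials, and
$$s_a\in\frac{2i}\omega\sum_{j\in S_a}y_j+\frac{2\pi}\omega\mathbb Z-2\mathbb N_0\quad\text{for some }S_a\text{ with }|S_a|=k_a .$$
Each term is holomorphic in $(z,y)$ as long as its exponent stays apart from the others. The same holds for the sum over a group of colliding exponents. All this remains true if the arguments of $F$ are permuted.

*Proof.* Fix $a$, and put $k=k_a$ and $\tau=\tau_1\cdots\tau_k$. Thus $\tau$ is the shift $g_a\mapsto g_a-i\omega$.

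Iterating (3.1) expresses $F$ at a permuted point through elements of $\mathcal M$ at the original point. The coefficients are convergent power series in $e^{-2g_a}$, bounded uniformly in the other gaps. Apply this to
$$\tau F(z)=(\sigma^kF)(z_{k+1},\dots,z_N,z_1,\dots,z_k).$$
Only factors $1/\mathsf v(z_{jl})$ with $j\le k<l$ occur, and they tend to $q^{-1}$. The constant term is $q^{-k(N-k)}T_w\sigma^kF=q^{-k(N-k)}Y_1\cdots Y_kF$, where $w$ interchanges the two groups of variables. The shift of $e^{\rho_{\rm out}}$ cancels the power of $q$. So
$$\tau[F]=[Y_1\cdots Y_kF]+e^{-2g_a}(\cdots),$$
where the dots denote a combination of the same kind.

The polynomial $\prod_{|S|=k}(t-\prod_{j\in S}\mathsf y_j)$ annihilates $Y_1\cdots Y_k$ on $\mathcal M$. Iterating, we get
$$\chi_a(\tau)[F]=O(e^{-2Kg_a+C|g|}),\qquad \chi_a(t)=\prod_{l=0}^{K-1}\prod_{|S|=k}\Big(t-e^{2i\omega l}\prod_{j\in S}\mathsf y_j\Big).$$
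This holds for bounded $\operatorname{Im}g$, with $C$ independent of $K$. It also holds with permuted arguments.

Let $\mathcal L(s)$ be the Laplace transform of $[F]$ in $g_a\in[g_0,\infty)$. By Cauchy's theorem, $\chi_a(e^{-i\omega s})\mathcal L(s)$ is the Laplace transform of $\chi_a(\tau)[F]$ plus integrals over vertical segments. So $\mathcal L$ is meromorphic for $\operatorname{Re}s>C-2K$, with poles at the stated exponents. In vertical strips it is bounded for large $|\operatorname{Im}s|$.

The same applies to the second derivative of $[F]$, so $\mathcal L(s)=e^{-sg_0}[F](g_0)/s+O(s^{-2})$. We may therefore move the inversion contour to the left and collect residues.

The shifts in different gaps commute. Applying several $\chi_a$ at once thus gains a factor $e^{-2K\max g_a}$, the maximum being over those $a$. So we can treat the gaps in turn. For large $K$, every remainder is negligible on the cone. The holomorphy statements follow because the terms are contour integrals. ∎

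The *main exponent* $s^0$ is defined by $e^{s^0\cdot g}=e^{2i\mathbf r\cdot y/\omega}$. In the *region of $A$*, the coordinates $x^{(a)}$ of successive letters are separated by the large gaps $g_a$. There $\rho_{\rm out}(x)$ is formed with the coordinates listed in the order of $A$.

**Lemma 9.** Let $A'$ have the same breathers as $A$, in the same places. For generic $\theta$, the term with exponent $s^0$ of $e^{\rho_{\rm out}}\psi_{A'}$ in the region of $A$ is
$$\delta_{AA'}\operatorname{sgn}A\prod_a\psi_{A_a}(x^{(a)},\theta_a).$$

*Proof.* First take $y$ as in Lemma 2, and write $F^\infty=\lim e^{-s^0\cdot g}[F]$, with the limit taken along rays in the cone.

If an exponential polynomial has the same limit along all rays in an open cone, then its other terms decay there. So the limit in Lemma 2 determines $Q_{s^0}$ for $J$ and excludes all terms that are at least as large. By holomorphy of the coefficients, Lemma 2 then holds for complex $z$ too. Every $F\in\mathcal M$ is a sum of shifts of $J$ with convergent coefficients, so $F^\infty$ exists, also with permuted arguments.

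Let $\mathsf R_{jk}=\mathsf v(z_{jk})+(q-\mathsf v(z_{jk}))s_{jk}$, where $s_{jk}$ is the transposition. Then
$$Y_j=\mathsf R_{j,j+1}\cdots\mathsf R_{jN}\,\tau_j\,\mathsf R_{1j}^{-1}\cdots\mathsf R_{j-1,j}^{-1}.$$
For $j\prec k$ we have $\mathsf R_{jk}\to q$, and these powers of $q$ cancel against the shift of $e^{\rho_{\rm out}}$. Thus $(Y_jF)^\infty=Y_j'F^\infty$, where $Y_j'$ is the Cherednik operator of the block containing $j$.

Let $\epsilon=\epsilon(A)$, and let $\zeta$ list the variables $z_j$ in the order of $\epsilon$. By (3.1), to leading order,
$$(p(Y)J)(z)\sim q^{-\operatorname{length}(w_\epsilon)}(p_\epsilon(Y)J)(\zeta).$$
The imaginary parts of $\zeta$ contribute to $e^{-\rho_{\rm out}}$ a factor $q^{-1/2}$ for each pair $+-$ in different blocks, and $q^{1/2}$ for each pair $-+$. So the main term of $e^{\rho_{\rm out}(x)}p(Y)J$ is
$$q^{-(nm-N+N')/2}\,\hat C(y)\ p_\epsilon(Y')\prod_aJ(\zeta_{B_a},y_{B_a}).$$
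Apply (3.3) in each block, and compare with (3.3) for the whole system. The main term of $e^{\rho_{\rm out}}\Psi$ is then
$$q^{-(nm-N+N')/2}\,\hat C(y)\bigotimes_a\Psi(x^{(a)},y_{B_a}).$$

This identity continues to the connected set of $y$ where $s^0$ stays apart from the other exponents. That set contains $y(\theta)$ for generic $\theta$. Indeed, since $\{1,\dots,k_a\}$ is a union of blocks, the real part of $\sum_{j\in S}y_j$ distinguishes it from every other $S$ of the same size. Now take residues and use (3.7). ∎

**Proof of Theorem 1(a).** First, no one-breather function $\psi_\ell$ vanishes identically. Let $N=2$ and $\theta=0$, and write $J=\mathsf J(z_{12})$. By (3.6), $\psi_\ell$ is a nonzero multiple of
$$\mathsf J(x_{12}+i\omega/2)-(-1)^\ell\,\mathsf J(x_{12}-i\omega/2).$$
The function $\mathsf J$ is holomorphic and decaying in the strip $|\operatorname{Im}u|\le\omega/2$. If the difference vanished, $\mathsf J$ would extend to a bounded periodic entire function, and so would be zero. But its defining integral is positive on $\mathbb R$.

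By Lemma 9, the functions $\psi_A(\cdot,\theta)$ with given breathers in given places are therefore linearly independent for generic $\theta$.

It remains to show that $\ker U^*=0$. The function $E$ is proper in $\theta$. By Lemma 7, it suffices to consider $\phi\in\ker U^*$ with bounded support. By Theorem 1(b), $E_r\phi\in\ker U^*$. By polynomial approximation, $\chi\phi\in\ker U^*$ for every bounded Borel function $\chi$ of $(E_1,\dots,E_N)$.

Since $|\operatorname{Im}y_j|<\omega/4$, the $E_r$ determine $\theta$ together with the places and types of the breathers. Localizing in these data gives
$$\sum_A\psi_A(\cdot,\theta)\phi_A(\theta)=0$$
for almost every $\theta$, where the sum runs over words with the same breathers in the same places. Hence $\phi=0$. ∎

**Proof of Theorem 1(c).** The packets $\psi$ in Lemma 7 form a core for our extension of $H$. Their quadratic form is given by (5.1) with $\chi=1$, together with its mirror image.

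If $b<a_0$, Lemma 3 shows that $\psi$ is holomorphic where all $|\operatorname{Im}x_{jk}|\le\pi/2$. By dominated convergence, $e^{-\varepsilon x\cdot x}\psi\to\psi$ in the form norm. Convolving $e^{-\varepsilon x\cdot x}\psi$ with narrow Gaussians approximates it in that norm by elements of $\mathcal D$. So $\mathcal D$ is a form core, which characterizes the Friedrichs extension. ∎

**Proof of Theorem 2(b).** By linearity and density, we may take $\phi$ smooth and supported in a small neighbourhood $\Omega$ of a generic point. Choose a cone whose interior contains the vectors $\pm(v_a-v_{a+1})_a$ for $\theta\in\Omega$. Expand $e^{\rho_{\rm out}}\psi_A$ on it by Lemma 8, combining exponents that agree identically in $\theta$. The real parts of the exponents do not depend on $\theta$.

*No term grows.* In the region of $A$, $\tilde W^{1/2}$ is asymptotic to $e^{\rho_{\rm out}}$ times the square roots of the internal weights of the breathers. Test $\tilde W^{1/2}\psi_A$ against a fixed bump function translated by $\mathbf r(g)$, dividing the bump by the ratio of these two weights. Since $U$ is bounded, the result is bounded in $L^2(\Omega)$, uniformly in $g$.

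Along a generic ray $g=\lambda g^0$, the leading part of the result has the form
$$e^{\varkappa\lambda}\lambda^k\sum_jc_j(\theta)e^{i\lambda\alpha_j(\theta)},$$
with frequencies $\alpha_j(\theta)$ that are distinct almost everywhere. If $\varkappa>0$, divide by $e^{\varkappa\lambda}\lambda^k$ and average the squared $L^2(\Omega)$ norm over $\lambda$. This gives $\sum_j\int|c_j|^2=0$. So every term either decays exponentially in the interior of the cone or has $\operatorname{Re}s=0$.

*The overlap.* The first vector in Theorem 2(b) has norm $\|\phi\|$, and the second has norm at most $\|\phi\|$. It therefore suffices to show that their inner product tends to $\|\phi\|^2$.

Cut off each $\Phi_\ell$ in the second vector to a large compact subset of $\mathbb R\setminus\{0\}$. The error is arbitrarily small, uniformly in $t$. Let $X_a$ be the mean of $x^{(a)}$. By non-stationary phase, the free packet is $O((|t|+|X|)^{-\infty})$ unless $X/t$ is close to the set of velocities.

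In the inner product we may thus replace $\psi_A$ by the terms with $\operatorname{Re}s=0$, and then integrate over all $X\in\mathbb R^{N'}$, with an error $o(1)$. The dependence on the total centre of mass is an exact plane wave.

If $\Omega$ is small, the frequencies of the terms with $s\ne s^0$ lie outside the Fourier support of the free packet, so these terms contribute zero. By Lemma 9 and Plancherel's theorem, the main term contributes $\|\phi\|^2$ times the squared norms of the cut-off functions $\Phi_\ell$. Removing the cutoffs gives $\|\phi\|^2$. ∎
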